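\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle_{\HH}}
\newcommand{\nh}[1]{\|#1\|_{\HH}}
\newcommand{\rem}{\medskip\noindent\underline{Remark:} }

\begin{document}

\title{On hypocoercivity and cutoff for dephased quantum lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
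We study the relaxation of interacting quantum lattice gases, such as the XXZ model, on a $d$-dimensional torus of side $N$ under dephasing noise of any fixed strength. Applying Lyapunov's direct method to the Wigner--Yanase information, we prove that the relative entropy decays at the diffusive rate $N^{-2}$. We then prove cutoff in every dimension: the mixing time in trace distance is asymptotic to $\frac{d}{8\pi^2D}N^2\log N$, where $D$ is the Green--Kubo diffusion coefficient.
\end{abstract}

\section{Introduction}\label{sec:1}

We consider hard-core bosons on the discrete torus $(\Z/N\Z)^d$ whose positions are monitored by an environment. Their density matrix $f(t)$ solves the Lindblad equation
\begin{equation}\label{lind}
 \partial_tf=-i[H,f]-\gamma\sum_x[n_x,[n_x,f]]\,,\qquad
 H:=\sum_{\{x,y\}:\,x\sim y}(a_x^*a_y+a_y^*a_x)+\sum_x\tau_xU\,,
\end{equation}
with a dephasing rate $\gamma>0$. Each site carries a copy of $\mathbb C^2$, with $a_x=|0\rangle\langle1|$, $n_x=a_x^*a_x$ and $Z_x=2n_x-1$. Translation by $x$ is denoted by $\tau_x$. The interaction $U$ is any real function of finitely many $n_y$ that is invariant under permutations and reflections of the coordinates. The choice $U=\frac\Delta4\sum_{y\sim0}Z_0Z_y$ gives the XXZ model with anisotropy $\Delta$. We always take $N\ge3$ and larger than the diameter of the support of $U$.

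The number of particles is conserved, so we work on the subspace with exactly $m$ particles. Let $\tr$ be the \emph{normalized} trace on this subspace, $\|B\|_p:=(\tr|B|^p)^{1/p}$, and $\|B\|$ the operator norm. A \emph{density} is an operator $f\ge0$ with $\tr f=1$, and the steady state is $f^\infty=1$. We want to determine the mixing time
$$
 t_{\rm mix}(\eps):=\inf\big\{t\ge0:\ \tfrac12\|f(t)-1\|_1\le\eps\ \text{ for all densities } f(0)\big\}\,.
$$

The first difficulty shows up in the entropy $\Ent f:=\tr(f\log f)-\tr f\,\log\tr f$. With $S(f|g):=\tr f(\log f-\log g)$, positive solutions satisfy
\begin{equation}\label{ep}
 \frac{d}{dt}\Ent f=-\frac\gamma2\sum_xS(f|Z_xfZ_x)\,.
\end{equation}
The right hand side vanishes whenever $f$ is a function of the $n_x$. Hence the entropy production does not control the entropy, and the usual route through a logarithmic Sobolev inequality \cite{KT} is closed. Relaxation needs both the Hamiltonian and the noise: the equation can at best be \emph{hypocoercive} \cite{Vi}.

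Equation \eqref{lind} is a standard model for diffusion in open quantum systems. For $d=1$ and $U=0$ it is solvable by the Bethe ansatz \cite{MEP}. For the XXZ chain, a relaxation time of order $N^2$ was obtained by perturbation theory for large $\gamma$ \cite{CB} and numerically at finite $\gamma$ \cite{Zn15}; see also \cite{BBJ,Zn10}. Fang, Lu and Tong \cite{FLT} proved mixing bounds for Lindblad equations by $L^2$ hypocoercivity. Their constants involve the norm of the generator, and for \eqref{lind} their estimate gives $t_{\rm mix}=O(N^{3d+2})$.

Our starting point is the method of Achleitner, Arnold and Carlen for BGK equations \cite{AAC}. They build a Lyapunov functional for an infinite system from a $2\times2$ matrix, taken from a two velocity model, which couples the undamped mode to the first damped one. We use such a matrix at every lattice site, to couple $n_x$ to the current leaving $x$. This gives our first result.

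\begin{theorem}\label{th:decay}
{\bf [entropy decay for \eqref{lind}]} There is $c=c(d,\gamma,U)>0$ such that for all $N$, all $m$ and all densities $f(0)$,
$$
 \Ent f(t)\le2e^{-ct/N^2}\Ent f(0)\,,\qquad t\ge0\,.
$$
\end{theorem}

Since $\|f-1\|_1^2\le2\Ent f$ and $\Ent f(0)\le N^d\log2$, the spectral gap of \eqref{lind} is at least $c/(2N^2)$, and $t_{\rm mix}=O(N^2\log N)$. Our main result identifies the leading term of the mixing time. It involves the Green--Kubo coefficient $D(\rho)\in(0,1/\gamma]$, defined in \eqref{gk} below.

\begin{theorem}\label{th:cutoff}
{\bf [cutoff for \eqref{lind}]} Fix $d\ge1$, $\gamma>0$ and $U$. If $N\to\infty$ and $m/N^d\to\rho\in(0,1)$, then for every $\eps\in(0,1)$,
$$
 \frac{t_{\rm mix}(\eps)}{N^2\log N}\longrightarrow\frac{d}{8\pi^2D(\rho)}\,.
$$
\end{theorem}

Thus the worst-case distance to equilibrium falls from $1$ to $0$ at a sharply defined time. In particular, the order $N^{-2}$ in Theorem \ref{th:decay} is optimal. We do not estimate the width of the cutoff window.

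The closest results that we know concern the classical symmetric exclusion process, for which Lacoin \cite{La} proved cutoff on the circle; see \cite{LY} for earlier bounds and \cite{Ch} for higher dimensions. There the Fourier modes of the particle density are exact eigenfunctions of the generator. For \eqref{lind} the current is not a gradient, and in general neither the slow eigenfunctions nor $D$ are explicit. We are not aware of an earlier cutoff theorem for an interacting diffusive lattice gas of this non-gradient type, classical or quantum.

In \S\ref{sec:2} we begin with a two site model, extend its Lyapunov functional to the lattice, and prove Theorem \ref{th:decay}. In \S\ref{sec:3} we construct $D$ together with local correctors for the current. Then \S\ref{sec:4} follows two quantities along the flow: the height $\log f$ in \S\ref{sec:41}--\S\ref{sec:42}, and the low Fourier modes of the particle density in \S\ref{sec:43}. Each controls the other, and iterating the two estimates in \S\ref{sec:44} gives Theorem \ref{th:cutoff}. Standard properties of the relative entropy (convexity, monotonicity under quantum channels, the Gibbs variational principle, and the inequalities of Klein and Pinsker) are used freely; see \cite{OP}.

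\section{Hypocoercivity in relative entropy}\label{sec:2}

We write $\A B:=i[H,B]$, $\Q_xB:=[n_x,[n_x,B]]=\frac12(B-Z_xBZ_x)$ and $\Q:=\sum_x\Q_x$. Observables evolve under $\LL:=\A-\gamma\Q$. The flow of \eqref{lind} preserves trace and positivity and fixes $1$. So it also preserves bounds of the form $f\le e^L$.

An operator $B$ has \emph{type} $S$ if $Z_xBZ_x=-B$ for $x\in S$ and $Z_xBZ_x=B$ for $x\notin S$. In this case $\Q B=|S|B$. Every operator is a sum of components of definite type, and the type of a product is the symmetric difference of the types. Operators of type $\emptyset$ are called \emph{diagonal}. The projection onto them is $\Pi:=\prod_x(1-\Q_x)$, and $\Pi^\perp:=1-\Pi$. A \emph{local observable} is an operator on finitely many sites that commutes with the particle number; only types with $|S|$ even occur in it. With $h_{xy}:=a_x^*a_y+a_y^*a_x$, the current $j_{xy}:=i(a_x^*a_y-a_y^*a_x)$ and $v_x:=\sum_{y\sim x}j_{xy}$, we have
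\begin{equation}\label{comm}
 i[h_{xy},n_y]=j_{xy}\,,\quad i[j_{xy},n_y]=-h_{xy}\,,\quad i[h_{xy},j_{xy}]=2(n_x-n_y)\,,\quad \A n_x=-v_x\,.
\end{equation}

\subsection{A two site model}

Take one particle on two sites $x,y$, with $H=h_{xy}$. By \eqref{comm}, the vector $u$ of expectations of $n_x-n_y$ and $j_{xy}$ solves $\dot u=-\CC u$, where
$$
 \CC=\begin{pmatrix}0&2\\-2&2\gamma\end{pmatrix}.\qquad\text{For}\quad
 \PP=\begin{pmatrix}1&-\eps\\-\eps&1\end{pmatrix}\quad\text{we get}\quad
 \CC^\top\PP+\PP\CC=\begin{pmatrix}4\eps&-2\gamma\eps\\-2\gamma\eps&4\gamma-4\eps\end{pmatrix},
$$
which is positive definite for small $\eps>0$. Up to a change of variables this is one Fourier mode of the two velocity BGK model in \cite[\S4.1]{AAC}. The off-diagonal entry of $\PP$ supplies the missing dissipation.

\subsection{Lyapunov's direct method on the lattice}

For a Hermitian operator $s$ put
$$
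 I_0(s):=\sum_x\|[n_x,s]\|_2^2\,,\qquad I_1(s):=\sum_x\|[v_x,s]\|_2^2\,,\qquad I:=I_0+I_1\,.
$$
We have $h_{xy}=-i[v_x,n_y]$ for $x\sim y$, and $\|[VW,s]\|_2\le\|V\|\,\|[W,s]\|_2+\|W\|\,\|[V,s]\|_2$. Hence, for every fixed polynomial $V$ in the operators $n_y$ and $h_{yz}$ with $y\sim z$,
\begin{equation}\label{leibniz}
 \sum_x\|[\tau_xV,s]\|_2^2\le C_V\,I(s)\,.
\end{equation}
Klein's inequality gives $S(f|g)\ge\|\sqrt f-\sqrt g\|_2^2$ when $\tr f=\tr g$. So \eqref{ep} implies
\begin{equation}\label{ep2}
 \frac d{dt}\Ent f\le-2\gamma I_0(\sqrt f)\,.
\end{equation}
The next lemma replaces $I_0$ by $I$, at the price of waiting one unit of time. The time weights in its proof go back to H\'erau \cite{He}. Twisted Fisher informations for classical BGK operators appear in \cite{Ev}.

\begin{lemma}\label{lem:hypo}
There is $C_1=C_1(d,\gamma,U)$ such that every solution $f\ge0$ of \eqref{lind} satisfies
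$$
 I\big(\sqrt{f(t+1)}\big)\le C_1\big[\Ent f(t)-\Ent f(t+1)\big]\,,\qquad t\ge0\,.
$$
\end{lemma}

\begin{proof}
It suffices to treat the interval $[0,1]$ and, by continuity, $f>0$. For Hermitian $V$ let $|V|_f:=\|[V,\sqrt f]\|_2$, with the associated real bilinear form $(\cdot,\cdot)_f$. By the theorem of Wigner and Yanase \cite{WY}, the map $f\mapsto|V|_f^2$ is convex. Its derivative in the direction $Z_yfZ_y-f$ is therefore at most $|V|_{Z_yfZ_y}^2-|V|_f^2=|Z_yVZ_y|_f^2-|V|_f^2$. Thus, for fixed $V$,
\begin{equation}\label{wy}
 \frac d{dt}|V|_f^2\le2(V,\A V)_f+\frac\gamma2\sum_y\big(|Z_yVZ_y|_f^2-|V|_f^2\big)\,.
\end{equation}
For $0<\eps\le1$ and $0\le t\le1$ define
$$
 E(t):=t\sum_x\big(|n_x|_{f(t)}^2+|n_x+\eps tv_x|_{f(t)}^2\big)\,.
$$
This is the quadratic form in the pairs $(n_x,v_x)$ with the matrix
$\PP(t)=\left(\begin{smallmatrix}2t&\eps t^2\\ \eps t^2&\eps^2t^3\end{smallmatrix}\right)$.
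We estimate three contributions to $E'$, evaluating $I_0$, $I_1$, $I$ at $\sqrt{f(t)}$.

The derivative of $\PP(t)$ contributes at most $2I_0+4\eps t\sqrt{I_0I_1}+3\eps^2t^2I_1$. By \eqref{leibniz} for $\A v_0$, the Hamiltonian terms in \eqref{wy} contribute
$$
 2t\sum_x\big[-(n_x,v_x)_f+(n_x+\eps tv_x,-v_x+\eps t\A v_x)_f\big]\le-2\eps t^2I_1+Ct\sqrt{I_0I}+C\eps^2t^3I\,.
$$
In the dephasing terms only $y=x$ and $y\sim x$ occur, and $|n_x|_f^2$ cancels. By \eqref{leibniz} for $Z_yv_0Z_y$ they contribute at most $C\eps t^2\sqrt{I_0I}+C\eps^2t^3I$. Altogether
$$
 E'\le-(2\eps-C\eps^2)\,t^2I_1+Ct\sqrt{I_0I_1}+CI_0\,,
$$
with $C$ independent of $\eps$. Fix $\eps$ with $C\eps\le1$. Young's inequality then gives $E'\le C'I_0$. Since $E(0)=0$ and $\PP(1)$ is positive definite, the claim follows from \eqref{ep2}.
\end{proof}

\subsection{Entropy decay}

We need the logarithmic Sobolev inequality for the classical exclusion process. Let $\mathbb E$ be the uniform average over configurations with a given number of particles in a box $\mathcal B\subset\Z^d$. Let $g^{xy}$ be the function $g$ with the occupations of $x$ and $y$ exchanged. Yau \cite{Ya} proved that
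\begin{equation}\label{lsi}
 \mathbb E\,g^2\log\frac{g^2}{\mathbb Eg^2}\le C\ell^2\sum_{x\sim y\text{ in }\mathcal B}\mathbb E(g^{xy}-g)^2
\end{equation}
for cubes of side $\ell$, with $C=C(d)$ independent of the number of particles.

Inequality \eqref{lsi} also holds for rectangular boxes with sides at most $\ell$, if the fraction of occupied sites lies in a fixed compact subset of $(0,1)$, on which $C$ may depend. Indeed, by the Bernoulli--Laplace inequality of Lee and Yau \cite{LY}, the left hand side is then at most $C|\mathcal B|^{-1}\sum_{x,y\in\mathcal B}\mathbb E(g^{xy}-g)^2$. Each exchange is a product of at most $2d\ell$ nearest neighbor exchanges along a coordinate path, and each bond lies on at most $C\ell|\mathcal B|$ such paths.

\begin{lemma}\label{lem:split}
For all $f\ge0$ we have $\Ent f=\Ent\Pi f+S(f|\Pi f)$ and
\begin{gather}
 \sum_{x\sim y}\big\|(\sqrt{\Pi f})^{xy}-\sqrt{\Pi f}\big\|_2^2\le C\,I(\sqrt f)\,,\label{diag}\\
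 S(f|\Pi f)\le\min\Big\{\frac12\sum_xS(f|Z_xfZ_x)\,,\ \ d\log N\;I_0(\sqrt f)+\tr f\Big\}\,.\label{coh}
\end{gather}
\end{lemma}

\begin{proof}
Let $\tr f=1$ and $s=\sqrt f$. The identity holds because $\tr(f\log\Pi f)=\tr(\Pi f\log\Pi f)$.

The exchange of $x$ and $y$ is implemented by the unitary $W=h_{xy}+1-(n_x-n_y)^2$. The value of $\sqrt{\Pi f}$ at a configuration is the length of the corresponding column of $s$. So the triangle inequality bounds each term in \eqref{diag} by $\|WsW-s\|_2^2=\|[W,s]\|_2^2$, and \eqref{leibniz} applies.

Applying the commuting conditional expectations $1-\Q_x$ one after another, and using monotonicity, gives $S(f|\Pi f)\le\sum_xS_x$ with $S_x:=S\big(f\,|\,\frac12(f+Z_xfZ_x)\big)$. Convexity yields the first bound in \eqref{coh}. For the second, the unit vectors $s$ and $Z_xsZ_x$ of the Hilbert--Schmidt space are purifications of $f$ and $Z_xfZ_x$. By monotonicity, $S_x$ is at most the von Neumann entropy of the equal mixture of these two pure states. This mixture has the eigenvalues $q=\|[n_x,s]\|_2^2$ and $1-q$. Finally,
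$-q\log q-(1-q)\log(1-q)\le q\log N^d+\log(1+N^{-d})$.
\end{proof}

We regard the torus as a cube with some extra bonds. Then \eqref{lsi}, Lemma \ref{lem:split} and \eqref{ep} give, for positive solutions,
$$
 \Ent f\le CN^2I(\sqrt f)-\frac1\gamma\,\frac d{dt}\Ent f\,.
$$
Integrate over $[t+1,t+2]$, and use Lemma \ref{lem:hypo} and the monotonicity of $\Ent f$. The result is
$$
 \Ent f(t+2)\le C'N^2\big[\Ent f(t)-\Ent f(t+2)\big]\,,
$$
and it extends to all $f\ge0$ by continuity. Iteration proves Theorem \ref{th:decay}.

\section{The diffusion coefficient}\label{sec:3}

In this section we work on $\Z^d$ at a fixed $\rho\in(0,1)$, and put $\chi:=\rho(1-\rho)$ and $J_i:=j_{0,e_i}$. Our aim is to write $J_i$ as a gradient, up to a time derivative and a small error. Such decompositions are the basis of Varadhan's non-gradient method \cite{Va}, and the use of a graded basis follows Landim and Yau \cite{LaY}. We need in addition that the error has no diagonal part.

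\subsection{Extensive observables}

Let $\omega_\rho$ be the product state with $\omega_\rho(n_x)=\rho$ and $\omega_\rho(a_x)=0$. As in \cite{AD}, let $\HH$ be the Hilbert space obtained from the local observables and the form
$$
 \ip B{B'}:=\sum_{x\in\Z^d}\big[\omega_\rho(B^*\tau_xB')-\omega_\rho(B^*)\omega_\rho(B')\big]\,.
$$
Constants and differences $\tau_xB-B$ vanish in $\HH$. Put $\xi_x:=\chi^{-1/2}(n_x-\rho)$. A \emph{word} of size $s\ge1$ is a product over $s$ distinct sites of factors $\xi_x$, $\chi^{-1/4}a_x$ or $\chi^{-1/4}a_x^*$, with equally many factors $a$ and $a^*$. The words, taken modulo translations, form an orthonormal basis of $\HH$. Let $P_s$ project onto size $s$. It commutes with $\Pi$ and $\Q$. Note that $\nh{J_i}^2=2\chi$.

The derivation $\A$ is antisymmetric, because $\omega_\rho\circ\A=0$. Hence
\begin{equation}\label{diss}
 \re\ip B{\LL B}\le-2\gamma\nh{\Pi^\perp B}^2\,.
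\end{equation}
If $W$ is a word of size $s$, then $\A W$ is a combination of words whose sizes differ from $s$ by at most a constant $s_0$. The absolute values of its coefficients sum to at most $Cs$. By antisymmetry and Schur's test, $\|\A P_s\|\le Cs$. So $\LL$ extends continuously to $P_s\HH$ for each $s$.

Let $\psi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and be affine in between. For $u\in\HH$ put $u_\ell:=\sum_s\psi(s/\ell)P_su$. Antisymmetry gives
$$
 |\re\ip u{\A u_\ell}|=\frac12\Big|\sum_{s,s'}\big[\psi(s'/\ell)-\psi(s/\ell)\big]\re\ip{P_su}{\A P_{s'}u}\Big|\le C\sum_{s\ge\ell-s_0}\nh{P_su}^2\,,
$$
since only $\ell-s_0\le s,s'\le2\ell+s_0$ with $|s-s'|\le s_0$ contribute. Therefore
\begin{equation}\label{cut}
 \limsup_{\ell\to\infty}\re\ip u{\LL u_\ell}\le-2\gamma\nh{\Pi^\perp u}^2\,,\qquad u\in\HH\,.
\end{equation}
Let $z>0$, and let $u$ be orthogonal to $(z-\LL)B$ for all local $B$. Then $u\perp(z-\LL)u_\ell$, and \eqref{cut} forces $u=0$. So the closure of $\LL$, which still satisfies \eqref{diss}, has a resolvent at every $z>0$. The Green--Kubo formula is
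\begin{equation}\label{gk}
 D=D(\rho):=\frac1\chi\lim_{z\downarrow0}\ip{J_1}{(z-\LL)^{-1}J_1}\,.
\end{equation}

\subsection{Correctors for the current}

For $s\ge2$ let $\Gamma_s$ be the following connected graph. Its vertices are the sets $A\subset\Z^d$ with $s-1$ elements. Its oriented edges are the pairs $(A,A')=(A_0\cup\{x\},A_0\cup\{y\})$ with $x\sim y$. Put $\xi_A:=\prod_{x\in A}\xi_x$ and $j(A,A'):=\xi_{A_0}j_{xy}$, which has size $s$. From \eqref{comm} and the rule for types,
\begin{equation}\label{graph}
 \LL\xi_A=-\chi^{-1/2}\sum_{A'\sim A}j(A,A')\,,\qquad\Pi\LL j(A,A')=2\chi^{1/2}(\xi_A-\xi_{A'})\,.
\end{equation}
Let $\mathcal C$ be the linear span of the following local observables:
\begin{enumerate}
\item[(i)] the words whose type is neither empty nor a nearest neighbor bond;
\item[(ii)] the products $\xi_{A_0}h_{xy}$ with $x\sim y$ and $x,y\notin A_0$;
\item[(iii)] the sums of $j(A,A')$ along closed paths in $\Gamma_s$, $s\ge3$.
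\end{enumerate}
Every $G\in\mathcal C$ satisfies the operator identities $\Pi G=\Pi\LL G=0$, and is orthogonal to the $J_i$. Put
$$
 \mathcal G:=\mathcal C+\operatorname{span}\{J_1,\dots,J_d\}\,,\qquad
 \mathcal V:=\{u\in\Pi^\perp\HH:\ u\perp\LL\xi_A\text{ for all }A\}\,.
$$
Both spaces are invariant under each $P_s$. For $G\in\mathcal G$ we have $\Pi\A G=0$ in $\HH$, so $\mathcal G\subset\mathcal V$ by antisymmetry.

\begin{lemma}\label{lem:hodge}
For each $s$, the space $P_s\mathcal G$ is dense in $P_s\mathcal V$.
\end{lemma}

\begin{proof}
Let $u\in P_s\mathcal V$ be orthogonal to $\mathcal G$. By (i) and (ii), $u$ lies in the closed span of the $j(A,A')$. For $s\le2$ this gives $u=0$, so let $s\ge3$. The function $\zeta(A,A'):=\ip{j(A,A')}u$ is antisymmetric and translation invariant. It is square summable over the translation classes of edges. We must show $\zeta=0$.

By (iii), $\zeta(A,A')=g(A')-g(A)$ for some function $g$ on $\Gamma_s$. The difference $g(A+e_i)-g(A)$ does not depend on $A$. Moving the points one at a time writes it as a sum of $s-1$ values of $\zeta$, and these tend to zero as $\operatorname{diam}A\to\infty$. So $g$ is translation invariant.

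Now apply the Poincar\'e inequality implied by \eqref{lsi} to $g$ in a cube of side $4\ell$. Each class of edges occurs at most $(4\ell)^d$ times in the cube. Each class of sets with sup-norm diameter at most $2\ell$ occurs at least $(2\ell)^d$ times. Hence, for a suitable constant $c_\ell$,
$$
 \sum_{[A]:\ \operatorname{diam}A\le2\ell}|g(A)-c_\ell|^2\le C\ell^2\sum_{[A,A']}|\zeta(A,A')|^2\,,
$$
where brackets denote translation classes. Put $g_\ell(A):=\psi(\operatorname{diam}A/\ell)\,(g(A)-c_\ell)$. By the last bound, the gradients $g_\ell(A')-g_\ell(A)$ have bounded square sums. They converge pointwise to $\zeta$, and hence weakly. On the other hand, $u\in\mathcal V$ and \eqref{graph} give $\sum_{A'\sim A}\zeta(A,A')=0$. Since $g_\ell$ is supported on finitely many classes, summation by parts shows that its gradient is orthogonal to $\zeta$. Thus $\zeta=0$.
\end{proof}

\begin{lemma}\label{lem:corr}
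The limit \eqref{gk} exists. With $\beta:=\nh{\A J_1}^2/(8\chi)$ it satisfies
\begin{equation}\label{Dbound}
 \frac\gamma{\gamma^2+\beta}\le D\le\frac1\gamma\,.
\end{equation}
Moreover, for each $\delta>0$ there are $\alpha\in\mathbb R$ and Hermitian local observables $F_i,r_i$, $1\le i\le d$, such that, as operators,
\begin{equation}\label{fd}
 J_i+\LL F_i=\alpha(n_0-n_{e_i})+r_i\,,\qquad\Pi r_i=0\,,
\end{equation}
with $\nh{r_i}\le\delta$ and $|\alpha-D|\le\delta$.
\end{lemma}

\begin{proof}
Let $F$ range over sums of a diagonal local observable and an element of $\mathcal G$. Then $\LL F\in\Pi^\perp\HH$. Suppose that $u\in\Pi^\perp\HH$ is orthogonal to all these $\LL F$. Then $u\in\mathcal V$, and $u\perp\LL u_\ell$ by Lemma \ref{lem:hodge}. So $u=0$ by \eqref{cut}. Consequently $\nh{J_1+\LL F}$ can be made arbitrarily small.

This norm does not increase if we replace $F$ by its Hermitian part and average over the reflections of the coordinates $2,\dots,d$. In $\HH$, the averaging removes the components $J_2,\dots,J_d$. We may thus take $F=F'+\frac\alpha2J_1$, where $F'$ is the sum of a diagonal observable and an element of $\mathcal C$. Then $\Pi\LL F=\alpha(n_0-n_{e_1})$. So \eqref{fd} holds for $i=1$ with $r:=J_1+\Pi^\perp\LL F$, and $\ip{J_1}F=\chi\alpha$. Permuting the coordinates gives the other directions.

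The vector $v:=(z-\LL)^{-1}J_1-F$ solves $(z-\LL)v=r-zF$. By \eqref{diss},
$$
 2\gamma\nh{\Pi^\perp v}^2\le\nh r\,\nh{\Pi^\perp v}+\tfrac z4\nh F^2\,.
$$
As $\nh r$ can be arbitrarily small, $\Pi^\perp(z-\LL)^{-1}J_1$ is Cauchy as $z\downarrow0$. Its limit $w$ satisfies $\nh{w-\Pi^\perp F}\le\nh r/(2\gamma)$. Hence $D=\ip{J_1}w/\chi$ exists, and $|\alpha-D|\le\nh r/(\gamma\sqrt{2\chi})$.

Finally we test $J_1+\LL F=r$ in $\HH$ with $F$ and with $J_1$, and let $\nh r\to0$. Since $\A J_1\in\Pi^\perp\HH$, this gives
$$
 \chi D\ge2\gamma\nh w^2\,,\qquad\ip{\A J_1}w=2\chi(1-\gamma D)\,.
$$
If $\beta=0$, then $D=1/\gamma$. Otherwise Bessel's inequality for the orthogonal vectors $J_1$ and $\A J_1$ yields $D(1-\gamma D)\ge\gamma(1-\gamma D)^2/\beta$, which is \eqref{Dbound}.
\end{proof}

\rem For the XXZ chain, $\A J_1=-2\Delta(n_{-1}-n_2)h_{01}$ in $\HH$, so $\beta=2\Delta^2\chi$. The limit in Theorem \ref{th:cutoff} then lies between $\gamma/(8\pi^2)$ and $(\gamma+2\Delta^2\chi/\gamma)/(8\pi^2)$.

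\section{Relaxation far from equilibrium}\label{sec:4}

We return to the torus, with $\rho_N:=m/N^d\to\rho$ and $N$ large. Constants may now depend on $\rho$. A quantity is \emph{negligible} if it is $O(N^{-M})$ for every $M$, uniformly over the solutions and parameters under consideration. For a set $E$ of configurations, $\one_E$ is the corresponding diagonal projection and $\Prob_f(E):=\tr(f\one_E)$. We say that $f$ is \emph{supported in} $E$ if $f=\one_Ef\one_E$.

For a real function $\varphi$ on the unit torus define the diagonal operator
$$
 X(\varphi):=N^{-d/2}\sum_x\varphi(x/N)(n_x-\rho_N)\,,\qquad\|\varphi\|_N^2:=N^{-d}\sum_x\varphi(x/N)^2\,.
$$
We use the real Fourier basis $\varphi_k(y):=\cos(2\pi k\cdot y)+\sin(2\pi k\cdot y)$, $k\in\Z^d$. Put $X_k:=X(\varphi_k)$ and $|X|_K:=\max_{0<|k|\le K}|X_k|$. Note that $X_0=0$ and $X_k^2\le2N^d$.

\subsection{A two-scale entropy inequality}\label{sec:41}

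In the state $\omega_{\rho_N}$, the particle number $m$ has probability at least $1/(N^d+1)$. Hence $\tr G\le(N^d+1)\,\omega_{\rho_N}(G)$ for every $G\ge0$ that conserves the particle number. Hoeffding's inequality gives
\begin{equation}\label{hoeff}
 \Prob_1(|X(\varphi)|>u)\le2(N^d+1)\,e^{-2u^2/\|\varphi\|_N^2}\,.
\end{equation}
More generally, let $B$ be a Hermitian local observable, let $-1\le c_x\le1$, and put $B[c]:=N^{-d/2}\sum_xc_x(\tau_xB-\omega_{\rho_N}(B))$. For all real $u$ and all densities $g$,
\begin{equation}\label{subg}
 \log\tr e^{uB[c]}\le C_B(u^2+\log N)\,,\qquad|\tr(gB[c])|\le C_B(\Ent g+\log N)^{1/2}\,.
\end{equation}
For the first bound, split $B[c]$ into a bounded number of sums whose terms have disjoint supports. Then use the convexity of $\log\tr\exp$, and Hoeffding's lemma in the product state. The second bound follows from the Gibbs variational principle by optimizing in $u$.

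Next, cut the unit torus into $\ell^d$ half-open cubes $Q_i$ of side $1/\ell$, and put $\mathcal B_i:=\{x:x/N\in Q_i\}$. Let $0\le m_i\le|\mathcal B_i|$ be integers with sum $m$. The elementary lower bound for binomial probabilities gives
\begin{equation}\label{boxes}
 -\log\Prob_1(\text{each $\mathcal B_i$ contains $m_i$ particles})\le\sum_i\Big[\frac{(m_i-\rho_N|\mathcal B_i|)^2}{\rho_N(1-\rho_N)|\mathcal B_i|}+\log(|\mathcal B_i|+1)\Big]\,.
\end{equation}
The following lemma is a two-scale inequality in the spirit of \cite{GOVW}.

\begin{lemma}\label{lem:two}
There is $C_0$ such that $\Ent f\le C_0N^2I(\sqrt f)+\tr f$ for all $f\ge0$. Moreover, for each $\eps>0$ there are $K\ge1$ and $C_\eps$ such that, for large $N$ and all $f\ge0$,
$$
 \Ent f\le\eps N^2I(\sqrt f)+C_\eps\tr\big[f\,(|X|_K^2+\log N)\big]\,.
$$
\end{lemma}

\begin{proof}
The first claim follows from \eqref{lsi} and Lemma \ref{lem:split}. For the second, let $\tr f=1$. By \eqref{coh} it suffices to bound the entropy of the classical density $g:=\Pi f$. Put $\Sigma:=\sum_iX(\one_{Q_i})^2$.

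By the chain rule, $\Ent g$ is the relative entropy of the law of the particle numbers $(m_i)$, plus the mean conditional entropy. The first part is at most $C_\ell(\tr g\Sigma+\log N)$ by \eqref{boxes}. Given $(m_i)$, the uniform measure is a product over the boxes. If all ratios $m_i/|\mathcal B_i|$ lie in $[\frac\rho2,\frac{1+\rho}2]$, we apply the tensorized form of \eqref{lsi}. Otherwise we bound the conditional entropy by $N^d\log2$, which is then at most $C_\ell\Sigma$. With \eqref{diag} we obtain
$$
 \Ent g\le C\ell^{-2}N^2I(\sqrt f)+C_\ell(\tr g\Sigma+\log N)\,,
$$
where $C$ does not depend on $\ell$. Fix $\ell$ with $C\ell^{-2}\le\eps/4$.

Write each $\one_{Q_i}$ as a trigonometric polynomial with frequencies $|k|\le K$, plus a remainder $\phi_i$. Then $\Sigma\le C_{K,\ell}|X|_K^2+2\sum_iX(\phi_i)^2$. By \eqref{hoeff}, $\tr\exp(X(\phi_i)^2/\|\phi_i\|_N^2)\le3(N^d+1)$. So the variational principle gives
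$$
 \tr gX(\phi_i)^2\le\|\phi_i\|_N^2\,(\Ent g+C\log N)\,.
$$
For large $K$ and then large $N$ we have $2C_\ell\sum_i\|\phi_i\|_N^2\le\frac12$, and the term $\Ent g$ is absorbed on the left.
\end{proof}

\subsection{Decay of the height}\label{sec:42}

Theorem \ref{th:decay} controls the mean of $\log f$. To iterate over $\log N$ steps we need bounds that hold up to negligible mass. We obtain them by applying Lemma \ref{lem:hypo} to all the solutions $f+b$, $b>0$. The truncation used below is familiar from the spectral profile method for Markov chains \cite{GMT}.

\begin{lemma}\label{lem:height}
For each $\kappa\in(0,1)$ there are $K,T\in\mathbb N$ and $\Lambda>0$ with the following property. Let $L\ge(\log N)^3$, $0\le f(0)\le e^L$ and $\tr f(0)\le1$. Let $\mathrm{tail}(t)$ be the trace of the spectral part of $f(t)$ above $e^{\kappa L}$.
\begin{enumerate}
\item[(a)] The quantity $\mathrm{tail}(TN^2)$ is negligible.
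\item[(b)] If $\sup_{t\le N^2}\Prob_{f(t)}(|X|_K^2>L/\Lambda)$ is negligible, then so is $\mathrm{tail}(N^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (b). Take $K$ and $C_\eps$ from Lemma \ref{lem:two} for $\eps:=\kappa/(640C_1)$, and any $\Lambda\ge8C_\eps/\kappa$. Fix $M>0$. For large $N$ the probabilities in (b) are at most $N^{-M-d}$.

For $1\le t\le N^2$ and $b\ge e^{\kappa L/2}$ put $s:=(\sqrt{f(t)+b}-\sqrt{2b})_+$. By functional calculus,
$$
 \tfrac1{20}\,f(t)\,\one_{(2b,\infty)}(f(t))\le s^2\le f(t)\,.
$$
The support projection of $s$ has trace at most $1/b$. So Jensen's inequality gives $\Ent s^2\ge\frac{\kappa L}2\tr s^2$. Also $\tr(s^2|X|_K^2)\le\frac L\Lambda\tr s^2+2N^{-M}$. Lemma \ref{lem:two} for $s^2$ therefore yields
$$
 \frac{\kappa L}4\tr s^2\le\eps N^2I(s)+2C_\eps N^{-M}\,.
$$
Since $s$ is a $1$-Lipschitz function of $\sqrt{f(t)+b}$, expansion in an eigenbasis shows $I(s)\le I(\sqrt{f(t)+b})$. Let $g_b(x):=(x+b)\log(1+x/b)-x$ and $G_b(t):=\tr g_b(f(t))$. This differs from $\Ent(f(t)+b)$ by a constant, so it is nonincreasing. Lemma \ref{lem:hypo} for $f+b$ now gives
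\begin{equation}\label{level}
 \frac{\kappa L}{80}\tr\big[f(t)\one_{(2b,\infty)}(f(t))\big]\le C_1\eps N^2\big[G_b(t-1)-G_b(t)\big]+2C_\eps N^{-M}\,.
\end{equation}

Put $\nu:=M\log N/L$, which is at most $\frac12$ for large $N$, and $y(t):=\tr f(t)^{1+\nu}$. Then $y(0)\le e^{\nu L}=N^M$. From $g_b''(x)=1/(x+b)$ and $g_b(0)=g_b'(0)=0$ we find
$$
 \int_0^\infty\nu b^{\nu-1}g_b(x)\,db=c_\nu\,x^{1+\nu}\,,\qquad c_\nu:=\frac{\pi}{(1+\nu)\sin\pi\nu}\le\frac2\nu\,.
$$
Multiply \eqref{level} by $\nu b^{\nu-1}$ and integrate over $e^{\kappa L/2}\le b\le e^L$. The integral of the nonnegative difference $G_b(t-1)-G_b(t)$ may be extended to all $b>0$. This gives
$$
 \frac{\kappa L}{160}\big[y(t)-2N^{\kappa M/2}\big]\le\frac{2C_1\eps N^2}\nu\big[y(t-1)-y(t)\big]+2C_\eps\,.
$$
By the choice of $\eps$, for large $N$,
$$
 y(t-1)-y(t)\ge\frac{2M\log N}{N^2}\big[y(t)-3N^{\kappa M/2}\big]\,.
$$
After $N^2$ steps we obtain $y(N^2)\le4N^{\kappa M/2}$. Hence $\mathrm{tail}(N^2)\le e^{-\nu\kappa L}y(N^2)\le4N^{-\kappa M/2}$. Since $M$ is arbitrary, (b) follows.

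For (a) we use the first inequality of Lemma \ref{lem:two} instead, which needs no information on $X$. Then \eqref{level} holds for all $t\ge1$ with $C_0$ in place of $\eps$. The same argument applies with $T:=\lceil C_0/\eps\rceil$.
\end{proof}

\subsection{Decay of the Fourier modes}\label{sec:43}

Next we show that each $X_k$ follows the heat equation, with an error small compared to the square root of the height. The proof uses Davies' exponential weights \cite{Da}, corrected by Lemma \ref{lem:corr}, in a Schatten norm with exponent close to one. Put $\lambda:=4\pi^2D$.

\begin{lemma}\label{lem:modes}
For each $k\ne0$ and $\delta'>0$ there is $\eta>0$ with the following property. Let $X=X_k$ or $X=-X_k$, let $(\log N)^3\le L\le\eta N^d$, and let $|u|\le\sqrt L$. Suppose that $0\le f(0)\le e^L$, that $\tr f(0)\le1$, and that $f(0)$ is supported in $\{X\le u\}$. Then
$$
 \sup_{t\le N^2}\Prob_{f(t)}\big(X>e^{-\lambda|k|^2t/N^2}u+\delta'\sqrt L\big)\quad\text{is negligible.}
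$$
\end{lemma}

\begin{proof}
Take $\alpha,F_i,r_i$ from Lemma \ref{lem:corr} for a small $\delta\in(0,D)$, to be chosen at the end, and fix $M>0$. Constants $C_k$ do not depend on $\delta$, the corrector or $M$. The constants in $O(\cdot)$ may depend on all three.

\medskip\noindent\underline{Step 1: The corrected mode.}
Write $X=X(\varphi)$ and $c_i(x):=\varphi((x+e_i)/N)-\varphi(x/N)$. Then $|c_i|\le C_k/N$ and $\sum_xc_i(x)=0$. Define
$$
 Y:=X+N^{-d/2}\sum_{x,i}c_i(x)\,\tau_xF_i\,,\qquad\mathcal R:=N^{-d/2}\sum_{x,i}c_i(x)\,\tau_xr_i\,.
$$
By \eqref{comm}, \eqref{fd} and summation by parts,
\begin{equation}\label{LY}
 \LL Y=-\mu X+\mathcal R\,,\qquad\mu:=4\alpha\sum_i\sin^2(\pi k_i/N)\,.
\end{equation}
Put $Y_a:=X+a(Y-X)$ for $0\le a\le1$. Let $B$ be a translate of a fixed local observable. For $|z|\le1$ we have, in operator norm,
\begin{equation}\label{bch}
 [Y_a,B]=O(N^{-d/2-1})\,,\qquad e^{zY_a}Be^{-zY_a}=B+z[Y_a,B]+O(N^{-d-2})\,.
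\end{equation}
The first bound holds because $B$ conserves the particle number, so that only the oscillation of $\varphi$ on the support of $B$ enters $[X,B]$. For the same reason $[Y_a,[Y_a,B]]$ is local and of norm $O(N^{-d-2})$. We expand the higher commutators into local terms. At the $n$th step each term meets $O(n)$ summands of $Y_a$, each of norm $O(N^{-d/2})$. So the rest of the exponential series is dominated by a geometric series.

\medskip\noindent\underline{Step 2: The weighted norm.}
Fix $t_*\le N^2$ and put
$$
 \nu:=\frac{M\log N}L\,,\qquad p:=1+\nu\,,\qquad\theta_*:=\frac{M\log N}{\delta\sqrt L}\,,\qquad\theta(t):=\theta_*e^{-\mu(t_*-t)}\,.
$$
Both $\nu$ and $\theta_*$ tend to zero. For $0\le t\le t_*$ define
$$
 W:=e^{\theta(t)Y_a/2}\,,\qquad\sigma:=Wf(t)W\,,\qquad\Psi(t,a):=\log\tr\sigma^p\,.
$$
(We may assume $f\ne0$.) Let $s:=\sigma^{p/2}/\|\sigma^{p/2}\|_2$ and $\langle B\rangle:=\tr(s^2B)$. We shall bound the derivatives of $\Psi$ at points where $\Psi\ge-L$. At such points, $\sigma\le e^Le^{\theta Y_a}$ and \eqref{subg} give
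$$
 \Ent s^2\le\log\tr s^4\le2pL+\log\tr e^{2p\theta Y_a}-2\Psi\le7L\,.
$$
By \eqref{subg} again,
\begin{equation}\label{YX}
 \theta\,|\langle Y-X\rangle|=O(\theta_*\sqrt L/N)=O(\log N/N)\,.
\end{equation}
Duhamel's formula and \eqref{bch} give $\partial_aW=\big[\frac\theta2(Y-X)+O(N^{-2})\big]W$. Hence $|\partial_a\Psi|\le1$ for large $N$.

\medskip\noindent\underline{Step 3: The time derivative at $a=1$.}
With $\tilde H:=WHW^{-1}$ and $\tilde Z_x:=WZ_xW^{-1}$,
$$
 \partial_t\sigma=\frac{\mu\theta}2(Y\sigma+\sigma Y)-i(\tilde H\sigma-\sigma\tilde H^*)+\frac\gamma2\sum_x(\tilde Z_x\sigma\tilde Z_x^*-\sigma)\,.
$$
By \eqref{bch},
$$
 -i(\tilde H-\tilde H^*)=\theta\A Y+O(N^{-2})\,,\qquad\tilde Z_x=(1+\theta\Q_xY)Z_x+O(N^{-d-2})\,,
$$
and $\Q_xY=O(N^{-d/2-1})$. For $b,c\ge0$, the weighted arithmetic-geometric mean inequality gives
$$
 p\,b^\nu c\le(1-\nu)c^p+2\nu(bc)^{p/2}=\nu b^p+c^p-\nu(b^{p/2}-c^{p/2})^2\,.
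$$
Applied to pairs of eigenvalues of $\sigma$, it shows that
$$
 \frac{p\tr(\sigma^\nu\tilde Z_x\sigma\tilde Z_x^*)}{\tr\sigma^p}\le\nu\langle\tilde Z_x\tilde Z_x^*\rangle+\langle\tilde Z_x^*\tilde Z_x\rangle-\nu\|[\tilde Z_x,s]\|_2^2\,.
$$
Up to errors $O(N^{-d-2})$ we have $\tilde Z_x\tilde Z_x^*=1+2\theta\Q_xY$, $\tilde Z_x^*\tilde Z_x=1-2\theta\Q_xY$ and $\|[\tilde Z_x,s]\|_2^2\ge2\|[n_x,s]\|_2^2$. Summing all contributions,
$$
 \partial_t\Psi\le p\theta\langle\mu Y+\LL Y\rangle+2\gamma\nu\theta\langle\Q Y\rangle-\gamma\nu I_0(s)+O(N^{-2})\,.
$$
By \eqref{LY} and \eqref{YX} this becomes
\begin{equation}\label{dPsi}
 \partial_t\Psi\le p\theta\langle\mathcal R\rangle+2\gamma\nu\theta\langle\Q Y\rangle-\gamma\nu I_0(s)+O(N^{-2})\,.
\end{equation}

\medskip\noindent\underline{Step 4: The off-diagonal terms.}
Let $B_x$ be Hermitian with $Z_xB_xZ_x=-B_x$, and put $s':=Z_xsZ_x$. Then $2\langle B_x\rangle=\tr\big[((s-s')s+s'(s-s'))B_x\big]$. The Cauchy--Schwarz inequality gives
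\begin{equation}\label{odd}
 \Big|\sum_x\langle B_x\rangle\Big|\le2I_0(s)^{1/2}\Big(\sum_x\langle B_x^2\rangle\Big)^{1/2}\,.
\end{equation}
With $B_x=\Q_xY$ we get $|\langle\Q Y\rangle|\le O(N^{-1})\,I_0(s)^{1/2}$.

For $\mathcal R$ we fix $i$ and split $r_i=\sum_Sr_S$ by type. No $S$ is empty, since $\Pi r_i=0$. Let $x_S$ be the lexicographically first point of $S$, and put $\bar r:=\sum_S\tau_{-x_S}r_S$. Distinct translates of $\bar r$ have no type in common. Therefore $\omega_\rho(\bar r^2)=\nh{r_i}^2\le\delta^2$. The $i$th part of $\mathcal R$ equals $\sum_xB_x$ with
$$
 B_x:=N^{-d/2}\sum_Sc_i(x-x_S)\,\tau_{x-x_S}r_S=N^{-d/2}\big[c_i(x)\tau_x\bar r+O(N^{-2})\big]\,,
$$
and $Z_xB_xZ_x=-B_x$. By \eqref{subg} and $\Ent s^2\le7\eta N^d$,
$$
 N^{-d}\sum_x\langle\tau_x\bar r^2\rangle\le\omega_{\rho_N}(\bar r^2)+C_{\bar r^2}\sqrt{8\eta}\le2\delta^2\,,
$$
provided that $\eta$ is small and $N$ is large. This fixes $\eta$, independently of $M$. Now \eqref{odd} gives $|\langle\mathcal R\rangle|\le C_k\delta N^{-1}I_0(s)^{1/2}$. We insert both bounds into \eqref{dPsi} and use Young's inequality:
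$$
 N^2\partial_t\Psi\le C_k\frac{\delta^2\theta_*^2}\nu+O(1)=C_kM\log N+O(1)\,.
$$

\medskip\noindent\underline{Step 5: Integration.}
The assumptions on $f(0)$ give $\Psi(0,0)\le p\theta(0)u+M\log N$. This bound exceeds $-L$, because $|\theta(0)u|=O(\log N)$. We follow $\max\{\Psi,-L\}$ along the three segments joining $(0,0)$, $(0,1)$, $(t_*,1)$ and $(t_*,0)$. Since $\|\sigma\|_1\le\|\sigma\|_p$, we obtain
$$
 \log\tr\big(f(t_*)e^{\theta_*X}\big)\le\frac{\Psi(t_*,0)}p\le\theta_*e^{-\mu t_*}u+(C_k+1)M\log N+O(1)\,.
$$
By Markov's inequality,
$$
 \Prob_{f(t_*)}\big(X>e^{-\mu t_*}u+(C_k+2)\delta\sqrt L\big)=O(N^{-M})\,.
$$
Finally, $|N^2\mu-\lambda|k|^2|\le C_k\delta$ for large $N$, and $|u|\le\sqrt L$. The lemma follows if $\delta$ is small enough in terms of $\delta'$ and $k$.
\end{proof}

\subsection{Cutoff}\label{sec:44}

We now prove Theorem \ref{th:cutoff}. Put $q:=e^{-\lambda}$, and fix $\eps\in(0,\frac12)$ so small that
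$$
 q+\eps<1\,,\qquad q-2\eps>\max\{q/2,\ q^2+\eps\}\,.
$$
Take $K$ and $\Lambda$ from Lemma \ref{lem:height} for $\kappa=q^2/4$. We may assume $\Lambda\ge1/\chi$. Then take $\eta$ from Lemma \ref{lem:modes} for $\delta'=\eps/(2\sqrt\Lambda)$ and all $0<|k|\le K$. Put $L(R):=4\Lambda R^2$ and $R_0:=\eta_0N^{d/2}$, where $0<\eta_0<\chi/2$ and $4\Lambda\eta_0^2\le\eta$. Define
$$
 \mathcal U(R):=\big\{f:\ 0\le f\le e^{L(R)},\ \tr f\le1,\ f\text{ is supported in }\{|X|_K\le R\}\big\}\,.
$$
We write $f\preceq g$ if $f\le g+g'$ for some $g'\ge0$ of negligible trace. The flow preserves this relation. Below it is iterated $O(\log N)$ times with a constant factor at each step. This multiplies the errors by a fixed power of $N$, so they remain negligible. We also use the pinching inequality
\begin{equation}\label{pinch}
 g\le n\sum_{i=1}^n\one_{E_i}\,g\,\one_{E_i}
\end{equation}
for $g\ge0$ and a partition $E_1,\dots,E_n$ of the configurations.

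Let $f(0)\in\mathcal U(R)$ with $(\log N)^2\le R\le R_0$. By Lemma \ref{lem:modes}, for $t\le N^2$ and $0<|k|\le K$,
\begin{equation}\label{step1}
 |X_k|\le(e^{-\lambda|k|^2t/N^2}+\eps)R\quad\text{outside a set of negligible $\Prob_{f(t)}$-measure.}
\end{equation}
Since $L(R)/\Lambda=4R^2$, Lemma \ref{lem:height}(b) applies. As $\kappa L(R)=L(qR/2)$, it provides an operator $g$ with
\begin{equation}\label{step2}
 0\le g\le f(N^2)\preceq g\,,\qquad g\le e^{L(qR/2)}\,.
\end{equation}

\medskip\noindent\underline{Upper bound.}
Apply \eqref{pinch} to $g$, the set $\{|X|_K\le(q+\eps)R\}$ and its complement. By \eqref{step1} and \eqref{step2},
\begin{equation}\label{up}
 f(0)\in\mathcal U(R)\quad\Longrightarrow\quad f(N^2)\preceq2\tilde g\ \text{ for some }\tilde g\in\mathcal U((q+\eps)R)\,.
\end{equation}
An arbitrary density satisfies $f(0)\le e^{N^d}$. Lemma \ref{lem:height}(a), with $\kappa=\eta_0^2/2$, gives a constant $T$ such that $f(TN^2)\preceq g$, where $0\le g\le e^{R_0^2/2}$ and $\tr g\le1$. By \eqref{hoeff}, $\Prob_g(|X|_K>R_0)$ is negligible. So $f(TN^2)\preceq2\tilde g$ for some $\tilde g\in\mathcal U(R_0)$.

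We iterate \eqref{up} until the radius first drops below $(\log N)^2$. For large $N$ this takes
$$
 n_+\le\frac{d\log N}{2\,|\log(q+\eps)|}
$$
steps. Then $f:=f((T+n_+)N^2)$ satisfies $f\le e^{L'}+g'$, where $L'=O((\log N)^4)$ and $g'\ge0$ has negligible trace. For the projection $P:=\one_{(2e^{L'},\infty)}(f)$ we get $\tr fP\le\frac12\tr fP+\tr g'$, so $\tr fP$ is negligible. Since $f\le e^{N^d}$, it follows that $\Ent f=O((\log N)^4)$. Theorem \ref{th:decay} and Pinsker's inequality now give
\begin{equation}\label{upper}
 \sup_{f(0)}\big\|f(n_+N^2+CN^2\log\log N)-1\big\|_1\longrightarrow0\,.
\end{equation}

\medskip\noindent\underline{Lower bound.}
Let $\mathcal W(R)$ consist of those $f\in\mathcal U(R)$ that are supported in $\{\pm X_k\ge(1-\eps)R\}$, for one sign and one $k$ with $|k|=1$.

We first find a density in $\mathcal W(R_0)$. Use the boxes of \eqref{boxes}, and let $\bar\varphi_i$ be the average of $\varphi_{e_1}(x/N)$ over $\mathcal B_i$. Choose integers $m_i$ with sum $m$, each within distance $1$ of $|\mathcal B_i|\big(\rho_N+(1-\frac\eps2)\eta_0\bar\varphi_i\big)$. Let $E$ be the set of configurations with these particle numbers. On $E$,
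$$
 N^{-d/2}X_k=(1-\tfrac\eps2)\eta_0\,\delta_{k,e_1}+O(K/\ell)+o(1)\,,\qquad0<|k|\le K\,.
$$
So $E\subset\{X_{e_1}\ge(1-\eps)R_0,\ |X|_K\le R_0\}$ for a large fixed $\ell$. Since $\sum_i|\mathcal B_i|\bar\varphi_i^2\le N^d$, inequality \eqref{boxes} gives $-\log\tr\one_E\le2R_0^2/\chi\le L(R_0)$. Hence $\one_E/\tr\one_E\in\mathcal W(R_0)$.

Now let $f(0)\in\mathcal W(R)$ with $(\log N)^2\le R\le R_0$. Apply Lemma \ref{lem:modes} to $\mp X_k$ with $u=-(1-\eps)R$. Together with \eqref{step1}, it shows that outside a set of negligible $\Prob_{f(N^2)}$-measure,
$$
 (q-2\eps)R\le|X|_K\le(q+\eps)R\,,\qquad\max_{1<|k|\le K}|X_k|\le(q^2+\eps)R\,.
$$
On this set of configurations the maximum $|X|_K$ is attained at some $|k|=1$. We partition the set according to the maximizing $k$, the sign of $X_k$, and the size of $|X|_K$. This gives a bounded number of cells. Each lies in a set $\{\pm X_k\ge(1-\eps)R',\ |X|_K\le R'\}$ with $|k|=1$ and $(q-2\eps)R\le R'\le(q+\eps)R$. By \eqref{step2} and \eqref{pinch},
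$$
 f(N^2)\preceq C\sum_{i\le C}g_i\,,\qquad g_i\in\mathcal W(R_i')\,,\qquad(q-2\eps)R\le R_i'\le R\,,
$$
with $C$ independent of $N$ and $R$.

Start from $f(0)=\one_E/\tr\one_E$ and iterate $n_-$ times, where $n_-$ is the largest integer with $(q-2\eps)^{n_-}R_0\ge(\log N)^2$. Then
$$
 n_-=(1+o(1))\,\frac{d\log N}{2\,|\log(q-2\eps)|}\,.
$$
All the resulting operators $g_i$ are supported in $E':=\{|X|_K\ge\frac12(\log N)^2\}$. Thus $\Prob_{f(n_-N^2)}(E')\to1$, while $\Prob_1(E')\to0$ by \eqref{hoeff}. Consequently
\begin{equation}\label{lower}
 \tfrac12\big\|f(n_-N^2)-1\big\|_1\longrightarrow1\,.
\end{equation}

The distance $\|f(t)-1\|_1$ is nonincreasing in $t$. So by \eqref{upper} and \eqref{lower}, for every threshold in $(0,1)$, all limit points of $t_{\rm mix}/(N^2\log N)$ lie between $d/(2|\log(q-2\eps)|)$ and $d/(2|\log(q+\eps)|)$. As $\eps\to0$, both bounds tend to $d/(2\lambda)=d/(8\pi^2D)$. This proves Theorem \ref{th:cutoff}. \qed

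\begin{thebibliography}{99}

\bibitem{AAC} F. Achleitner, A. Arnold, E. A. Carlen, On linear hypocoercive BGK models, arXiv:1510.02290.

\bibitem{AD} D. Ampelogiannis, B. Doyon, Rigorous bound on hydrodynamic diffusion for chaotic open spin chains, arXiv:2501.07749.

\bibitem{BBJ} M. Bauer, D. Bernard, T. Jin, Stochastic dissipative quantum spin chains (I): Quantum fluctuating discrete hydrodynamics, SciPost Phys. 3 (2017), 033.

\bibitem{CB} Z. Cai, T. Barthel, Algebraic versus exponential decoherence in dissipative many-particle systems, Phys. Rev. Lett. 111 (2013), 150403.

\bibitem{Ch} J. P. Chen, The cutoff profile for exclusion processes in any dimension, preprint (2021).

\bibitem{Da} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, Amer. J. Math. 109 (1987).

\bibitem{Ev} J. Evans, Hypocoercivity in Phi-entropy for the linear relaxation Boltzmann equation on the torus, SIAM J. Math. Anal. 53 (2021).

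\bibitem{FLT} D. Fang, J. Lu, Y. Tong, Mixing time of open quantum systems via hypocoercivity, arXiv:2404.11503.

\bibitem{GMT} S. Goel, R. Montenegro, P. Tetali, Mixing time bounds via the spectral profile, Electron. J. Probab. 11 (2006).

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani, M. G. Westdickenberg, A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit, Ann. Inst. H. Poincar\'e Probab. Stat. 45 (2009).

\bibitem{He} F. H\'erau, Short and long time behavior of the Fokker--Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007).

\bibitem{KT} M. J. Kastoryano, K. Temme, Quantum logarithmic Sobolev inequalities and rapid mixing, J. Math. Phys. 54 (2013), 052202.

\bibitem{La} H. Lacoin, The cutoff profile for the simple exclusion process on the circle, Ann. Probab. 44 (2016).

\bibitem{LaY} C. Landim, H.-T. Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes, Probab. Theory Related Fields 108 (1997).

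\bibitem{LY} T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, Ann. Probab. 26 (1998).

\bibitem{MEP} M. V. Medvedyeva, F. H. L. Essler, T. Prosen, Exact Bethe ansatz spectrum of a tight-binding chain with dephasing noise, Phys. Rev. Lett. 117 (2016), 137202.

\bibitem{OP} M. Ohya, D. Petz, \emph{Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{Va} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, Pitman Res. Notes Math. Ser. 283 (1993).

\bibitem{Vi} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009).

\bibitem{WY} E. P. Wigner, M. M. Yanase, Information contents of distributions, Proc. Natl. Acad. Sci. USA 49 (1963).

\bibitem{Ya} H.-T. Yau, Logarithmic Sobolev inequality for generalized simple exclusion processes, Probab. Theory Related Fields 109 (1997).

\bibitem{Zn10} M. \v Znidari\v c, Dephasing-induced diffusive transport in the anisotropic Heisenberg model, New J. Phys. 12 (2010), 043001.

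\bibitem{Zn15} M. \v Znidari\v c, Relaxation times of dissipative many-body quantum systems, Phys. Rev. E 92 (2015), 042143.

\end{thebibliography}

\end{document}
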